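\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{Localized Lipschitz estimates and critical Besov noise for singular SPDEs}
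\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a scale-invariant solution theory for $(\partial_t-\Delta)u=\phi(u)\xi$, with noise that is rough in space and time, in the full subcritical regime. The H\"older constant of a model is replaced by a Muckenhoupt weight, which plays the role of a variation control. We deduce Lipschitz dependence on Besov models in the optimal range, including the critical spaces, an invariance principle under $2+\eps$ moments, and a Cass--Litterer--Lyons estimate for compactly supported $\phi$.
\end{abstract}

\tableofcontents

\section{Introduction}

Regularity structures \cite{Hai14} provide a pathwise solution theory for the system
\begin{equation}\label{eq:main}
(\partial_t-\Delta)u=\sum_{i}\phi_i(u)\,\xi_i ,\qquad (t,x)\in[0,1]\times\R^d.
\end{equation}
The finitely many noises $\xi_i$ have parabolic H\"older regularity $\alpha-2$, $\alpha>0$, and are enhanced to a model. For $d=0$ this is a rough differential equation, and then the variation scale offers more than the H\"older scale. It is invariant under rescaling, it implies Besov estimates \cite{FKZ24}, and it yields integrable Lipschitz constants for Gaussian drivers \cite{CLL13}.

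Friz, Kern and Zorin-Kranich \cite[Section 1]{FKZ24} ask whether partial differential equations with space-time rough noise admit a similar treatment, in which localized estimates imply well-posedness in a range of function spaces. The linear ingredients have been studied in Besov spaces in \cite{HL17,ZK23,Hos23}, and models containing one factor of finite integrability are used in \cite{BH23}. We are not aware of a solution theory for models all of whose components have only Besov regularity.

We answer the question for \eqref{eq:main} at every order of the expansion. The argument has two parts. First, we solve the equation when the model is of unit size near each point $z$ only up to a radius $1/\lambda(z)$. Second, we produce such a function $\lambda$ from the norm at hand by a maximal function. Equations with gradient nonlinearities and noises with jumps are not treated.

\paragraph{Weights as controls}
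Let $D=d+2$, and let $B_r(z)$ denote parabolic balls. Roughly, $\lambda$ controls a model if, at the point $z$ and at scales $r\le1/\lambda(z)$, each occurrence of the noise contributes a factor $(r\lambda(z))^\alpha$. The analogous condition for a rough path is finite $2/\alpha$-variation with control $\int_s^t\lambda^2$.

\begin{theorem}[cf.\ Theorem~\ref{thm:local}]\label{thm:intro1}
Let $\alpha\in(0,1)$, $2/\alpha\notin\N$ and $\phi\in C_b^{\lfloor2/\alpha\rfloor+1}$. Suppose that a model is controlled by $\lambda$, that $\lambda^b$ is an $A_1$ weight for some $b>2$, and that
\[
\lim_{\rho\to0}\ \sup_z\int_0^\rho\Bigl(r\inf_{B_r(z)}\lambda\Bigr)^\alpha\frac{dr}r=0 .
\]
Then, for every bounded continuous initial datum, \eqref{eq:main} has a unique solution, which exists as long as it stays bounded. It depends on the datum and the model in a locally Lipschitz way.
\end{theorem}

Both conditions on $\lambda$ are invariant under parabolic rescaling. They do not require $\xi\in C^{\delta-2}$ for any $\delta>0$.

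\paragraph{Besov noise}
As for Besov rough paths \cite{FS22}, we measure a component with $n$ noises with integrability exponents $(p/n,q/n)$.

\begin{theorem}[cf.\ Theorem~\ref{thm:besov} and Proposition~\ref{prop:sharp}]\label{thm:intro2}
Let $s\in(0,1)$, $2/s\notin\N$, $1\le p<\infty$ and $0<q\le\infty$. If
\[
sp>D,\qquad\text{or}\qquad sp=D\ \text{ and }\ q\le1,
\]
then \eqref{eq:main} on the torus is locally well posed for $B^s_{p,q}$ models, and locally
\[
\|u-\tilde u\|_{L^\infty([0,T]\times\T^d)}+\|u-\tilde u\|_{B^s_{p,q}([t_*,T]\times\T^d)}
\lesssim_{t_*}\|u_0-\tilde u_0\|_\infty+\|\Pi-\tilde\Pi\|_{B^s_{p,q}},\qquad t_*>0.
\]
For all other $(p,q)$ this estimate is false.
\end{theorem}

The model contains only the symbols that have negative homogeneity at regularity $s$. Passing to the H\"older exponent $s-D/p$ would require more and more symbols as $sp\downarrow D$, and gives nothing at $sp=D$.

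\paragraph{Noise with few moments}
Besov norms of a random model are estimated by Fubini's theorem, without the loss in Kolmogorov's criterion. Thus $p>D/s$ moments suffice (Corollary~\ref{cor:moments}). At the regularity of space-time white noise in $d=1$ this reads $p>6$, which is the threshold for directed polymers \cite{DZ16}. The H\"older embedding with the same symbols would ask for $p>30$. We work out the following example.

\begin{theorem}[cf.\ Theorem~\ref{thm:donsker}]\label{thm:intro3}
The invariance principle for the generalised parabolic Anderson model on $\T^2$ holds for i.i.d.\ potentials with $2+\eps$ moments, for any $\eps>0$.
\end{theorem}

The closest result that we know, for the linear equation on the lattice, assumes more than six moments \cite{CGP17}.

\paragraph{Integrable Lipschitz constants}
Iterating a H\"older estimate on intervals of equal length gives a Lipschitz constant that is not integrable for Gaussian noise. For rough paths this was overcome in \cite{CLL13}. There are versions for PDEs with noise that is rough only in time \cite{GR25}, and for the $\Phi^4_2$ equation through stopping times \cite{KT22}. The next result uses no Markov or martingale structure.

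\begin{theorem}[cf.\ Theorem~\ref{thm:cll}]\label{thm:intro4}
Let $\phi$ be smooth and compactly supported. Let $\xi$ be Gaussian, with renormalised models that converge at regularity $\alpha-2$, and with memory exponent $\kappa<\alpha$. Then the Lipschitz constant $\cL$ of the flow of \eqref{eq:main} on a bounded set of data satisfies
\[
\PP(\log\cL>N)\le C\exp(-cN^{1+\alpha-\kappa}).
\]
\end{theorem}

For fractional Brownian motion with $H\le1/2$ one has $\kappa=0$ and $\alpha\uparrow2H$, which corresponds to the exponent $1+2H$ of \cite{CLL13}. We do not obtain this bound for general bounded $\phi$. For global bounds on the solution itself in that case, with H\"older models, see \cite{CFW26,ES26,SS26}.

\subsubsection*{Structure of this paper}
Section~\ref{sec:norms} introduces local norms and controls, and Section~\ref{sec:models} introduces models. Section~\ref{sec:rec} contains a weighted reconstruction lemma. We prove Theorem~\ref{thm:intro1} in Section~\ref{sec:lip} and Theorem~\ref{thm:intro2} in Section~\ref{sec:besov}. The two probabilistic results are proved in Section~\ref{sec:random}.

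\section{Local norms and controls}\label{sec:norms}

\subsection{Local norms}
Let $d\ge1$ and $L=\partial_t-\Delta$. For $z=(t,x)$ put $|z|=\max(|t|^{1/2},|x|_\infty)$, so that $|B_r(z)|=cr^D$. Sums over scales run over powers of $2$. Fix an integer $k_0\ge2$ and set
\[
|f|_{z,r}=\sup_\psi|\langle f,\psi_z^r\rangle|,\qquad
\psi^r_z(t',x')=r^{-D}\psi\Bigl(\frac{t'-t}{r^2},\frac{x'-x}r\Bigr),
\]
where $\psi\in C_c^\infty(B_1(0))$ and $\|\psi\|_{C^{k_0}}\le1$. If $f$ is defined only before some time $T\ge t$, we use only test functions supported before $T$. In either case $|f|_{z,r}\lesssim|f|_{z',R}$ whenever $B_r(z)\subset B_R(z')$ and $R\lesssim r$. \emph{Affine} will mean affine in space and constant in time. For such a function,
\begin{equation}\label{eq:affine}
|a_0|+r|a_1|\lesssim|a_0+a_1\cdot(\cdot-x)|_{z,r}.
\end{equation}

Let $P$ be the heat kernel and let $K=\sum_{R\le1}K_R$ be its usual truncation. Thus $K_R$ is smooth, is supported in $B_R(0)\cap\{t\ge0\}$, and has derivatives of parabolic order $l$ bounded by $C_lR^{2-D-l}$. Moreover $LK=\delta+S$ with $S\in C_c^\infty(B_1(0))$. Let $T^1_zg=g(z)$ and $T_z^2g=g(z)+\nabla g(z)\cdot(\cdot-x)$. If $j\in\{1,2\}$ and $\sum_{R\le1}R^{3-j}|f|_{z,R}<\infty$, put
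\[
K_z^jf=K*f-\sum_{R\le1}T_z^j(K_R*f).
\]
The next two statements are standard pointwise Schauder estimates, cf.\ \cite{CZ61} and \cite[Section 5]{Hai14}.

\begin{lemma}\label{lem:schauder}
For $r\le1$ we have $|K^j_zf|_{z,r}\lesssim\sum_{R\le2}R^2|f|_{z,R}\min\{(r/R)^j,(r/R)^{j-1}\}$.
\end{lemma}
\begin{proof}
For $R\ge r$, Taylor's formula bounds $(1-T_z^j)(K_R*f)$ on $B_r(z)$ by $CR^2(r/R)^j|f|_{z,2R}$. For $R<r$ we have $|K_R*f|_{z,r}\lesssim R^2|f|_{z,2r}$ and $|T^j_z(K_R*f)|_{z,r}\lesssim R^2(r/R)^{j-1}|f|_{z,R}$. Sum over $R$.
\end{proof}

\begin{corollary}\label{cor:schauder}
Let $1<\gamma<2$ and $t<T$. Let $w$ be a distribution on the part of $B_\rho(z)$ before time $T$, with $|w|_{z,\rho}\le1$ and $|Lw|_{z,r}\le r^{-2}(r/\rho)^\gamma$ for $r\le\rho$. There is a unique affine function $a=a_0+a_1\cdot(\cdot-x)$ with $|w-a|_{z,r}\lesssim(r/\rho)^\gamma$ for $r\le\rho$, and $|a_0|+\rho|a_1|\lesssim1$.
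\end{corollary}
\begin{proof}
Rescale to $z=0$ and $\rho=1$. Let $f=\chi Lw$, where $\chi\in C_c^\infty(B_1)$ equals $1$ on $B_{1/2}$. Lemma~\ref{lem:schauder} gives $|K_0^2f|_{0,r}\lesssim r^\gamma$. The remainder $h=w-K^2_0f$ satisfies $|h|_{0,1}\lesssim1$ and $Lh=-S*f$ on $B_{1/2}$. By the interior estimates for the heat equation, its derivatives are bounded on $B_{1/4}$. Take $a=T_0^2h$. Each of these steps uses only earlier times. Uniqueness follows from \eqref{eq:affine}.
\end{proof}

\subsection{Controls}
Fix $\alpha\in(0,1)$ with $2/\alpha\notin\N$, and $b>2$.

\begin{definition}
A \emph{control} with constant $A$ is a pair of functions $1\le\nu\le\lambda\le\infty$ in $L^b_{\rm loc}(\R^{1+d})$ with the following two properties. For every ball $B$,
\begin{equation}\label{eq:A1}
\fint_B\nu^b\le A\inf_B\nu^b,\qquad\fint_B\lambda^b\le A\inf_B\lambda^b .
\end{equation}
Moreover, $\cK(I)\to0$ uniformly as the length of the interval $I\subset[0,1]$ tends to $0$, where
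\[
\cK(I)=\sup_{z\in I\times\R^d}\int_0^{|I|^{1/2}}\vartheta(z,r)\frac{dr}r,\qquad
\vartheta(z,r)=\Bigl(r\inf_{B_r(z)}\nu\Bigr)^\alpha+\Bigl(r\inf_{B_r(z)}\lambda\Bigr)^{2\alpha}.
\]
\end{definition}

The case $\nu=\lambda$ is the one in Theorem~\ref{thm:intro1}. The second weight is needed only for the endpoint $q=1$ of Theorem~\ref{thm:intro2}. We write $\lambda_{zz'}=\max(\lambda(z),\lambda(z'))$, and likewise for other weights.

For balls $B'\subset B$, \eqref{eq:A1} gives the \emph{doubling property} $\inf_{B'}\lambda\le(A|B|/|B'|)^{1/b}\inf_B\lambda$. A sum of controls with constant $A$ is a control with constant $A$, and $\cK$ is subadditive under such sums up to a constant factor. Since the infima decrease with $r$,
\begin{equation}\label{eq:sum}
\sum_{r\le10|I|^{1/2}}\vartheta(z,r)\lesssim\cK(I),\qquad z\in I\times\R^d.
\end{equation}

\section{Models}\label{sec:models}

We use the symbols of \cite{Hai14}. \emph{Trees} are defined recursively as the products $\Xi_iX^k\cI\tau_1\cdots\cI\tau_l$, where $l\ge0$, $k$ is a spatial multi-index and the $\tau_j$ are trees. For any symbol $\sigma$, let $n(\sigma)$ count its noises, let $m(\sigma)$ count its factors $X_j$, and put
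\[
[\sigma]=\alpha n(\sigma)+m(\sigma).
\]
We drop the argument of $n$ and $m$ when it is clear. The usual homogeneity of a tree $\tau$ is $[\tau]-2$, and that of $\cI\tau$ is $[\tau]$.

Let $\cF$ be the finite set of trees with $[\tau]<2$. The \emph{generators} are the $X_j$ and the $\cI\tau$ with $[\tau]<2-\alpha$. Let $V$ be the span of $\one$ and the generators. Let $\cA$ be the span of the monomials $\sigma$ in the generators with $[\sigma]<2-\alpha$. Then $\cF$ consists of the products $\sigma\Xi_i$. The coefficient of $\sigma$ in $U$ is denoted by $U_\sigma$.

\begin{definition}
Let $\Omega\subset(0,1)\times\R^d$ have full measure. A \emph{family} $\Pi$ consists of distributions $\Pi_z\tau$ on $\R^{1+d}$, for $z\in\Omega$ and $\tau\in\cF$, with $\Pi_z\Xi_i=\xi_i$ and $\Pi_z(X_j\Xi_i)=(\cdot-x)_j\xi_i$, such that
\[
\Pi_z\cI\tau:=K_z^{\lceil[\tau]\rceil}\Pi_z\tau
\]
is defined for every generator $\cI\tau$.

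Put also $\Pi_z\one=1$ and $\Pi_zX_j=(\cdot-x)_j$. A family is a \emph{model} if there are multiplicative linear maps $\Gamma_{zz'}$, $z,z'\in\Omega$, that fix $\one$ and the $\Xi_i$ and have the following properties:
\begin{itemize}
\item $\Gamma_{zz'}X_j=X_j+(x-x')_j\one$;
\item $\Gamma_{zz'}\cI\tau-\cI\Gamma_{zz'}\tau$ is a polynomial in $X$ of degree less than $[\tau]$;
\item $\Pi_z\Gamma_{zz'}=\Pi_{z'}$ on $V$ and on $\cF$.
\end{itemize}
\end{definition}

We remove null sets from $\Omega$ without comment. Families form a linear space. We put $Y(z)=\sum_RK_R*\xi(z)$, so that $\Gamma_{zz'}\cI\Xi_i=\cI\Xi_i+(Y_i(z)-Y_i(z'))\one$.

\begin{definition}\label{def:controlled}
A family is \emph{controlled} by $(\nu,\lambda)$ if, for $z\in\Omega$ and $r\le1/\lambda(z)$,
\begin{align*}
|\Pi_z\tau|_{z,r}&\le r^{m-2}(r\lambda(z))^{\alpha n},&|\xi_i|_{z,r}&\le r^{-2}(r\nu(z))^\alpha,\\
|\Pi_z\cI\tau|_{z,r}&\le r^{m}(r\lambda(z))^{\alpha n},&|\Pi_z\tau|_{z,2}&\le\lambda(z)^{2-m},
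\end{align*}
for all trees in $\cF$ and all generators $\cI\tau$.
\end{definition}

This is in the spirit of the pointwise description of Sobolev functions in \cite{Haj96}. The property persists when the control is increased. A sum of families is controlled by a constant multiple of the sum of their controls.

\begin{example}\label{ex:holder}
Let $\|\Pi\tau\|_\alpha=\sup_{z,\,r\le2}r^{2-[\tau]}|\Pi_z\tau|_{z,r}$, and put
\[
\|\Pi\|_\alpha=\max_{\tau\in\cF}\|\Pi\tau\|_\alpha,\qquad\langle\Pi\rangle=1+\max_{\tau\in\cF}\|\Pi\tau\|_\alpha^{1/n(\tau)}.
\]
An admissible model in the sense of \cite{Hai14} restricts to a model with $\|\Pi\|_\alpha<\infty$. We call such models \emph{H\"older models}. By Lemma~\ref{lem:schauder} they are controlled by the constants $\nu=\lambda=C\langle\Pi\rangle^{1/\alpha}$. Then $\cK(I)$ is small as soon as $|I|^{\alpha/2}\langle\Pi\rangle$ is small.
\end{example}

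Two models are \emph{$\eps$-close} if one control controls $\Pi$, $\tilde\Pi$ and $\eps^{-1}(\Pi-\tilde\Pi)$. This normalisation of differences follows \cite[Section 3]{FKZ24}. As in \cite{Hai14}, the bounds on $\Gamma$ come for free.

\begin{lemma}\label{lem:gamma}
For a controlled model and $r=|z-z'|\le1/(2\lambda_{zz'})$, and for monomials $\sigma,\sigma'\in\cA$,
\[
|(\Gamma_{zz'}\sigma)_{\sigma'}|\lesssim r^{m(\sigma)-m(\sigma')}(r\lambda_{zz'})^{\alpha(n(\sigma)-n(\sigma'))}.
\]
The coefficient vanishes unless $n(\sigma')\le n(\sigma)$. For $\eps$-close models, $\Gamma-\tilde\Gamma$ obeys the same bound with an additional factor $\eps$.
\end{lemma}
\begin{proof}
The claims hold for $X_j$ and are stable under products. By induction on $n$, it remains to pass from a tree $\tau$ to $\cI\tau$. The polynomial $a=\Gamma_{zz'}\cI\tau-\cI\Gamma_{zz'}\tau$ satisfies
\[
\Pi_za=\Pi_{z'}\cI\tau-\Pi_z\cI\Gamma_{zz'}\tau .
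\]
By the induction hypothesis, $|\Pi_za|_{z,r}\lesssim r^{m(\tau)}(r\lambda_{zz'})^{\alpha n(\tau)}$. Now apply \eqref{eq:affine}. For the difference, subtract the two identities.
\end{proof}

\section{Reconstruction lemma}\label{sec:rec}

Fix $\gamma>2-\alpha$ so close to $2-\alpha$ that
\begin{equation}\label{eq:gamma}
\alpha/b+\gamma/2<1
\end{equation}
and no number $\alpha n+m$, with integers $n,m\ge0$, lies in $[2-\alpha,\gamma]$. Then $1<\gamma<2$ and $2<\alpha+\gamma<b$. Given a control and $I=[t_0,t_1]\subset[0,1]$, put $O=(t_0,t_1)\times\R^d$, $r_0=|I|^{1/2}$ and
\[
\mu(z)=8\lambda(z)+|t-t_0|^{-1/2},\qquad W=\nu^\alpha\mu^\gamma+\lambda^{2\alpha}\mu^{\gamma-\alpha}.
\]
Define $W_{zz'}$ by the same formula from $\nu_{zz'},\lambda_{zz'},\mu_{zz'}$.

For every $a<2$ we have $\fint_B\mu^a\lesssim\inf_B\mu^a$, so $\mu$ also has the doubling property. H\"older's inequality with $a$ close to $2$ and \eqref{eq:gamma} give
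\begin{equation}\label{eq:W}
\fint_BW\lesssim\inf_BW .
\end{equation}
The following lemma is a weighted form of the reconstruction theorem \cite{Hai14}. We state it for germs, as in \cite{CZ20,ZK23}.

\begin{lemma}\label{lem:rec}
There is $c_0>0$, depending only on $A$ and the fixed parameters, such that the following holds if $\cK(I)\le c_0$. Let $G_z$, $z\in\Omega\cap O$, be distributions, and set $G_z=0$ for $t<t_0$. Assume
\begin{align}
|G_z|_{z,r}&\le r^{-2}\bigl((r\nu(z))^\alpha+(r\lambda(z))^{2\alpha}\bigr)(1+r\mu(z)),&& r\le1/\lambda(z),\label{eq:size}\\
|G_z-G_{z'}|_{z,r}&\le r^{\alpha+\gamma-2}W_{zz'},&&|z-z'|\le r\le1/(2\lambda_{zz'}).\label{eq:coh}
\end{align}
Then there is a distribution $\cR$ on $O$ with
\begin{equation}\label{eq:rec}
|\cR-G_z|_{z,r}\lesssim r^{\alpha+\gamma-2}W(z),\qquad z\in\Omega\cap O,\quad r\le1/\mu(z),
\end{equation}
and this bound determines $\cR$ locally. Moreover, there is $v\in C_b(\bar O)$ with $Lv=\cR$, $v(t_0)=0$ and $\|v\|_\infty\lesssim\cK(I)$.
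\end{lemma}

\begin{proof}
\emph{Choice of base points.} For dyadic $\rho\le10r_0$, let $y$ run over the points of the grid $(t_1+\rho^2\mathbb Z)\times\rho\mathbb Z^d$ with time at most $t_1$. Let $\chi_y\in C_c^\infty(B_\rho(y))$ be rescaled translates of one function, with sum $1$ on $\{t\le t_1\}$.

By Chebyshev's inequality there is a point $z_y$ in the lower half of $B_\rho(y)$ at which $G$ is defined, and at which each of $\nu,\lambda,\mu$ is at most a constant times its infimum over $B_\rho(y)$. If $y$ is within distance $10\rho$ of $O$, then doubling and \eqref{eq:sum} give $\rho\lambda(z_y)\lesssim c_0^{1/(2\alpha)}$. We fix $c_0$ so that
\begin{equation}\label{eq:good}
\rho\lambda(z_y)\le1/16,\qquad\text{and hence}\qquad\rho\mu(z_y)\lesssim1 .
\end{equation}
Grid points farther from $O$ contribute only zero terms below.

\emph{Construction.} Put $\cR_\rho=\sum_y\chi_yG_{z_y}$. With $y'$ in the grid of scale $\rho/2$, we have on $\{t<t_1\}$
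\[
\cR_{\rho/2}-\cR_\rho=\sum_{y,y'}\chi_y\chi_{y'}(G_{z_{y'}}-G_{z_y}).
\]
In a nonzero term $|z_y-z_{y'}|\le3\rho$, so \eqref{eq:coh} applies at scale $3\rho$. By doubling, $W_{z_yz_{y'}}\lesssim\inf_{B_\rho(y)}W$. Tested against $\psi_z^r$ with $r\ge\rho$, the term is therefore bounded by $Cr^{-D}\rho^{\alpha+\gamma-2}\int_{B_\rho(y)}W$. We sum over $y,y'$ and over the scales. This shows that $\cR_\rho$ converges on $\{t<t_1\}$ to a distribution $\cR$ supported in $\{t\ge t_0\}$, and by \eqref{eq:W},
\begin{equation}\label{eq:tail}
|\cR-\cR_\rho|_{z,r}\lesssim\rho^{\alpha+\gamma-2}\inf_{B_{3r}(z)}W,\qquad\rho\le r .
\end{equation}

For \eqref{eq:rec}, take $\rho\in(r/2,r]$. Boundedly many $\chi_y$ meet $B_r(z)$. For these, $|z-z_y|\le3r\le1/(2\lambda_{zz_y})$ and $W_{zz_y}\lesssim W(z)$. Thus \eqref{eq:coh} bounds $\cR_\rho-G_z$ as required.

Suppose that two distributions satisfy \eqref{eq:rec} near the support of a test function $\psi$. Testing their difference against $\psi=\sum_y\chi_y\psi$, with base points $z_y$, gives $O(\rho^{\alpha+\gamma-2})$. Hence they agree.

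\emph{The heat potential.} Let $z\in\bar O$, $r\le4r_0$ and $\rho\in(r/2,r]$. By \eqref{eq:size}, \eqref{eq:good}, and \eqref{eq:tail} with $W$ evaluated at some $z_y$,
\[
|\cR|_{z,r}\lesssim r^{-2}\vartheta(z,r).
\]
Write $P=\sum_RP_R$, using a dyadic partition of unity in time, with $P_R$ supported in $R^2/16<t<R^2$. Only $R\le4r_0$ contribute to $P*\cR$ on $\bar O$. Splitting $P_R$ in space and using doubling, we get
\[
|P_R*\cR(z)|\lesssim\sum_{j\in\mathbb Z^d}e^{-|j|}\,\vartheta\bigl(z+(0,Rj),R\bigr)\lesssim\vartheta(z,R).
\]
Each $P_R*\cR$ is continuous and vanishes at time $t_0$. By the definition of a control, $v=\sum_RP_R*\cR$ converges uniformly, and \eqref{eq:sum} gives the bound.
\end{proof}

\section{Lipschitz estimates for singular SPDEs}\label{sec:lip}

We keep the notation of Section~\ref{sec:rec}. The key point is that an expansion at $z$ is needed only at scales $r\le1/\mu(z)$. All larger scales enter through the supremum norm of the solution.

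\subsection{Operations on modelled distributions}
Consider a function $U$ on $\Omega\cap O$ with values in $\cA$; the coefficients may be vectors. Let $\|U\|$ be the least constant such that, for all monomials $\sigma$,
\begin{align}
|U_\sigma(z)|&\le\|U\|\,\mu(z)^{m(\sigma)},\label{eq:U1}\\
|(U(z)-\Gamma_{zz'}U(z'))_\sigma|&\le\|U\|\,\mu_{zz'}^{m(\sigma)}\ell^{\gamma-[\sigma]}
\qquad\text{whenever }\ell:=\mu_{zz'}|z-z'|\le1/2.\label{eq:U2}
\end{align}
This norm is complete, and it does not increase when $\mu$ increases. For two models, $\|U;\tilde U\|$ is defined in the same way from the differences of the expressions inside the absolute values. In this subsection $\Pi,\tilde\Pi$ are $\eps$-close, and $\eps=0$ means $\Pi=\tilde\Pi$.

Let $k=\lfloor2/\alpha\rfloor$, so that $k\alpha>\gamma$. For $V$-valued $U$ with $U_\one=u$, let $\hat\phi(U)$ be the part in $\cA$ of $\sum_{l<k}\frac1{l!}D^l\phi(u)(U-u\one)^{\otimes l}$.

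\begin{lemma}[Composition]\label{lem:comp}
If $U,\tilde U$ are $V$-valued with norms at most $M$, then
\[
\|\hat\phi(U)\|\le C_M\|\phi\|_{C^{k+1}},\qquad
\|\hat\phi(U);\hat\phi(\tilde U)\|\le C_M\|\phi\|_{C^{k+1}}(\|U;\tilde U\|+\eps).
\]
\end{lemma}
\begin{proof}
We may take $\|\phi\|_{C^{k+1}}=1$. The bounds of type \eqref{eq:U1} are immediate, since $m$ is additive.

Fix $z,z'$ as in \eqref{eq:U2}. Substitute $\mu_{zz'}^{-m(g)}\ell^{[g]}y_g$ for each generator $g$. This turns elements of $\cA$ into polynomials in real variables $y=(y_g)$. The bound \eqref{eq:U2} then says that the coefficients of a polynomial are $O(\ell^\gamma)$. By Lemma~\ref{lem:gamma}, $\Gamma_{zz'}$ becomes composition with a map $J$ of degree one with bounded coefficients. The elements $U(z')$ and $U(z)$ become
\[
f'(y)=u(z')+\sum_g\ell^{[g]}a_g'y_g,\qquad f(y)=u(z)+\sum_g\ell^{[g]}a_gy_g=f'(Jy)+\ell^\gamma e(y),
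\]
where $a,a'$ and the coefficients of $e$ are bounded.

By Taylor's formula, $\hat\phi(U(z))$ becomes $\phi(f(y))+\ell^\gamma\varrho(u(z),a,y)$. Here $\varrho$ collects the discarded monomials, whose degrees exceed $\gamma$, and the integral remainder, which carries the factor $\ell^{k\alpha}$. So $\varrho$ is bounded and Lipschitz on bounded sets, uniformly in $\ell$. Therefore $\ell^{-\gamma}\bigl(\hat\phi(U(z))-\Gamma_{zz'}\hat\phi(U(z'))\bigr)$ becomes
\[
\int_0^1D\phi\bigl(f'(Jy)+\theta\ell^\gamma e(y)\bigr)e(y)\,d\theta+\varrho(u(z),a,y)-\varrho(u(z'),a',Jy).
\]
For $|y|\le1$ this is bounded, and it is Lipschitz in $(u(z),u(z'),a,a',e,J)$. These data change by $O(\|U;\tilde U\|+\eps)$ when we pass to $\tilde U$ and $\tilde\Pi$. Both claims follow from the equivalence of norms on polynomials of bounded degree.
\end{proof}

\begin{lemma}[Integration]\label{lem:int}
Let $\cK(I)\le c_0$ and $u_0\in C_b(\R^d)$. Let $H=(H_i)$ be $\cA$-valued with $\|H\|<\infty$, and put $F=\sum_iH_i\Xi_i$. Then Lemma~\ref{lem:rec} applies to a multiple of $G_z=\Pi_zF(z)$, and defines a distribution $\cR F$. Let $u$ be the bounded solution of $Lu=\cR F$ with $u(t_0)=u_0$. There is a $V$-valued $U=\mathcal S(u_0,H)$ with $U_\one=u$ and $U_{\cI\tau}=F_\tau$ for all generators $\cI\tau$, and
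\begin{align*}
\|U\|&\le C_0(\|u_0\|_\infty+\|H\|),\\
\|U;\tilde U\|&\le C_0\bigl(\|u_0-\tilde u_0\|_\infty+\|H;\tilde H\|+\eps(\|u_0\|_\infty+\|H\|)\bigr).
\end{align*}
\end{lemma}
\begin{proof}
Normalise $\|u_0\|_\infty+\|H\|=1$.

\emph{The germ.} Since $m\le1$ on $\cF$, \eqref{eq:size} holds up to a constant. Let $z,z',r$ be as in \eqref{eq:coh}, and write $\bar\mu=\mu_{zz'}$. Using $\nu$ for $n=1$ and $\lambda$ for $n\ge2$, we have at either base point, if it lies in $O$,
\[
|\Pi_z\tau|_{z,2r}\lesssim W_{zz'}\bar\mu^{-\alpha-\gamma}\,r^{m-2}(r\bar\mu)^{\alpha n}.
\]
If $2r\bar\mu>1$, we bound $G_z$ and $G_{z'}$ separately, using \eqref{eq:U1} and $[\tau]<\alpha+\gamma$. If $2r\bar\mu\le1$, the two points lie on the same side of $t_0$. When they lie in $O$, we have $G_z-G_{z'}=\Pi_z(F(z)-\Gamma_{zz'}F(z'))$, and the coefficient of $\tau$ is at most $\bar\mu^m(r\bar\mu)^{\alpha+\gamma-[\tau]}$. In all cases \eqref{eq:coh} holds up to a constant. Lemma~\ref{lem:rec} gives $\|u\|_\infty\lesssim1$.

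\emph{Expansion at one point.} Split $F=F^<+F^>$ according to whether $[\tau]<2-\alpha$ or $[\tau]>\gamma$. Fix $z$ and put $\rho=1/\mu(z)$, so that $B_\rho(z)\subset\{t>t_0\}$. The distribution $w=u-\Pi_z\cI F^<(z)$ satisfies $|w|_{z,\rho}\lesssim1$ and
\[
Lw=(\cR F-\Pi_zF(z))+\Pi_zF^>(z)-S*\Pi_zF^<(z).
\]
For $r\le\rho$, the first two terms have $|\cdot|_{z,r}\lesssim r^{-2}(r/\rho)^\gamma$, by \eqref{eq:rec} and Definition~\ref{def:controlled}. The third is bounded by $C\mu(z)^2$, by the bound at scale $2$ in that definition. Corollary~\ref{cor:schauder} yields $a_0,a_1$ such that $U(z)=a_0\one+a_1\cdot X+\cI F^<(z)$ satisfies \eqref{eq:U1} up to a constant, and
\begin{equation}\label{eq:expansion}
|u-\Pi_zU(z)|_{z,r}\lesssim(r\mu(z))^\gamma,\qquad r\le1/\mu(z).
\end{equation}
Letting $r\to0$ gives $a_0=u(z)$.

\emph{Two points.} Let $r=|z-z'|$, $\ell=r\bar\mu\le1/2$ and $E=U(z)-\Gamma_{zz'}U(z')$. Then
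\[
E_{\cI\tau}=(F(z)-\Gamma_{zz'}F(z'))_\tau+(\Gamma_{zz'}F^>(z'))_\tau .
\]
By \eqref{eq:U2} for $H$ and Lemma~\ref{lem:gamma}, $|E_{\cI\tau}|\lesssim\bar\mu^{m(\tau)}\ell^{\gamma-[\tau]}$. Hence $|E_{\cI\tau}\Pi_z\cI\tau|_{z,r}\lesssim\ell^\gamma$. Using \eqref{eq:expansion} at $z$ and $z'$, we also get $|\Pi_zE|_{z,r}\lesssim\ell^\gamma$. So the affine part of $E$ obeys the same bound, and \eqref{eq:affine} gives $|E_\one|+r|E_X|\lesssim\ell^\gamma$. This proves \eqref{eq:U2}.

\emph{Differences.} Lemma~\ref{lem:rec}, Corollary~\ref{cor:schauder} and \eqref{eq:affine} are linear statements. We apply them to $G-\tilde G$, $w-\tilde w$ and $E-\tilde E$. Each term estimated above is a product $fg$ of a coefficient $f$ and a component $g$ of $\Pi$ or $\Gamma$. Writing $fg-\tilde f\tilde g=(f-\tilde f)\tilde g+f(g-\tilde g)$ gives the second bound.
\end{proof}

\subsection{Contraction and Lipschitz dependence on data}

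\begin{definition}
A function $u\in C_b(I\times\R^d)$ is a \emph{solution} of \eqref{eq:main} on $I$ if, for some control of $\Pi$, there is a $V$-valued $U$ with $\|U\|<\infty$ such that, with $F=\sum_i\hat\phi_i(U)\Xi_i$,
\[
U_\one=u,\qquad U_{\cI\tau}=F_\tau,\qquad Lu=\cR F\ \text{ in }O.
\]
\end{definition}

Here $\cR F$ is constructed on short subintervals. The pieces agree, and do not depend on the control, by the uniqueness in Lemma~\ref{lem:rec}. Solutions restrict to subintervals. If two solutions, together with their $U$, agree on the overlap of their intervals, they can be joined: multiply the control by a large constant, so that each pair in \eqref{eq:U2} lies in one of the two intervals.

\begin{theorem}\label{thm:local}
For $A,M\ge1$ there are $c,C>0$ with the following property. Let $\Pi$ be a model with a control of constant $A$, let $\cK(I)\le c$, and let $\|\phi\|_{C^{k+1}}\le M$. For each $u_0\in C_b(\R^d)$ with $\|u_0\|_\infty\le M$ there is a unique solution $u$ on $I$ with $u(t_0)=u_0$.

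Suppose that $\tilde\Pi$ is $\eps$-close to $\Pi$ for this control, that $\|\tilde u_0\|_\infty\le M$, and that $\|u_0-\tilde u_0\|_\infty\le\eps$. Then
\begin{equation}\label{eq:lip}
\|u-\tilde u\|_{L^\infty(I\times\R^d)}\le C\eps .
\end{equation}
Moreover, let $\beta=\min(2\alpha,1)$ and $R_{zz'}=u(z)-u(z')-\sum_i\phi_i(u(z'))(Y_i(z)-Y_i(z'))$. For $z,z'\in\Omega\cap O$ with $\ell=\mu_{zz'}|z-z'|\le c$,
\begin{equation}\label{eq:localized}
|R_{zz'}|\le C\ell^\beta,\qquad|R_{zz'}-\tilde R_{zz'}|\le C\eps\,\ell^\beta .
\end{equation}
\end{theorem}

\begin{proof}
\emph{Reduction to small $\phi$.} For $\delta\in(0,1]$, replace
\[
\phi,\quad\Pi\tau,\quad U_\sigma,\quad(\nu,\lambda)\qquad\text{by}\qquad
\delta\phi,\quad\delta^{-n(\tau)}\Pi\tau,\quad\delta^{n(\sigma)}U_\sigma,\quad\delta^{-1/\alpha}(\nu,\lambda),
\]
and conjugate $\Gamma$ accordingly. The new model is controlled by the new control; the bound at scale $2$ uses $\alpha n<2-m$. The solutions $u$ and the constant $A$ are unchanged. The norm $\|U\|$ does not increase, and $\cK$ grows by a factor at most $\delta^{-2}$.

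\emph{Existence.} Let $\mathcal M(U)=\mathcal S(u_0,\hat\phi(U))$. By Lemma~\ref{lem:comp} we can choose $\delta=\delta(A,M)$ such that, on the ball $\|U\|\le C_0(M+1)$,
\[
\|\hat\phi(U)\|\le1,\qquad\|\hat\phi(U);\hat\phi(\tilde U)\|\le(2C_0)^{-1}(\|U;\tilde U\|+\eps).
\]
Take $c\le\delta^2c_0$. By Lemma~\ref{lem:int}, $\mathcal M$ is a contraction of this ball. Its fixed point gives a solution.

\emph{Estimates.} For two such fixed points, Lemma~\ref{lem:int} gives $\|U;\tilde U\|\le\frac12\|U;\tilde U\|+C\eps$. This implies \eqref{eq:lip}. Since $U_{\cI\Xi_i}=\phi_i(u)$, we have
\[
R_{zz'}=(U(z)-\Gamma_{zz'}U(z'))_\one+\sum_gU_g(z')(\Gamma_{zz'}g)_\one ,
\]
where the sum is over the generators other than the $\cI\Xi_i$. These have $[g]\ge\beta$. Now \eqref{eq:localized} follows from \eqref{eq:U1}, \eqref{eq:U2} and Lemma~\ref{lem:gamma}, provided $c\le\delta^{1/\alpha}/2$.

\emph{Uniqueness.} On a short interval, every solution gives a fixed point of $\mathcal M$. Indeed, bounded solutions of the linear heat equation are unique, so $U-\mathcal M(U)=a\cdot X$ for some function $a$. The $\one$-component of \eqref{eq:U2} gives $|a(z')\cdot(x-x')|\lesssim(\Lambda|z-z'|)^\gamma$ for nearby points of $\{\mu\le\Lambda\}$. Since $\gamma>1$, $a$ vanishes at the density points of these sets, and so almost everywhere.

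Given two solutions, take a common control. Choose $\delta$ so small that $\mathcal M$ is $\frac12$-Lipschitz on a ball containing both. If they agree at the start of an interval $I'$ with $\cK(I')\le\delta^2c_0$, they agree on $I'$. Finitely many such intervals cover $I$.
\end{proof}

\begin{remark}\label{rem:global}
For a given model and $\phi$, the existence time depends only on $\|u_0\|_\infty$. Hence the solution continues as long as it stays bounded, and Theorem~\ref{thm:intro1} follows. If $\phi$ is supported in $\{|u|\le M\}$, then $Lu=0$ on the open set $\{|u|>M\}$. By the maximum principle, data with $\|u_0\|_\infty\le M$ then give global solutions with $\|u\|_\infty\le M$.
\end{remark}

\begin{remark}
For a H\"older model our solution is the one of \cite{Hai14}. Indeed, $U$ lies in the space $\mathcal D^{\gamma,0}$ used there, and a modelled distribution is determined by its reconstruction and its non-polynomial part.
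\end{remark}

\section{Lipschitz estimates in the Besov setting}\label{sec:besov}

From now on all families are $1$-periodic in space and measurable in $z$. Let $s\in(0,1)$ with $2/s\notin\N$, let $1\le p<\infty$ and $0<q\le\infty$. Choose $\alpha\in(s/2,s)$ with $\lfloor2/\alpha\rfloor=\lfloor2/s\rfloor$. Then $\alpha n+m$ and $sn+m$ lie on the same side of $1$ and of $2$, so $\alpha$ and $s$ give the same symbols. Put
\[
\|\Pi\|_{B^s_{p,q}}=\max_{\tau\in\cF}\Bigl\|\Bigl(r^{2-m-sn}\bigl\||\Pi_z\tau|_{z,r}\bigr\|_{L^{p/n}((0,1)\times\T^d,\,dz)}\Bigr)_{r\le2}\Bigr\|_{\ell^{q/n}},
\]
with $r$ dyadic. For a function $u$ on a time slab, $\|u\|_{B^s_{p,q}}$ is the $\ell^q$ norm of $r^{-s}\sup_{|h|\le r}\|u(\cdot+h)-u\|_{L^p}$ over dyadic $r\le1$, where both arguments are required to lie in the slab.

We consider the three cases
\begin{itemize}
\item[(B1)] $sp>D$;
\item[(B2)] $sp=D$ and $q\le1$;
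\item[(B3)] $sp>\max(d,2)$, and all families are independent of time.
\end{itemize}
In each case we fix $2<b<b'<sp$. Note that $p/n>1$ on $\cF$.

\subsection{From Besov norms to controls}
We write $L^{p,q}$ for Lorentz spaces and $f^*$ for the decreasing rearrangement.

\begin{lemma}\label{lem:weights}
Assume one of (B1)--(B3). There are $A$ and a locally bounded function $\omega$ with $\omega(0+)=0$ such that every family with $\|\Pi\|_{B^s_{p,q}}\le\delta$ has a control of constant $A$ with
\[
\|\lambda\|_{L^{sp,sq}((0,1)\times\T^d)}\le C+\omega(\delta),\qquad\cK(I)\le C|I|^{\alpha/2}+\omega(\delta).
\]
Moreover, $\|Y\|_{B^s_{p,q}}\lesssim\delta$.
\end{lemma}
\begin{proof}
The function $\omega$ may change from line to line. Put $e_\tau=r^{2-m}|\Pi_z\tau|_{z,r}$ and $e_{\cI\tau}=r^{-m}|\Pi_z\cI\tau|_{z,r}$. By Lemma~\ref{lem:schauder} there is $\eta>0$ such that
\[
r^{-sn}e_{\cI\tau}(z,r)\lesssim\sum_{R\le2}\min(r/R,R/r)^{\eta}\,R^{-sn}e_\tau(z,R).
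\]
Convolution with a geometric sequence is bounded on every $\ell^q$. So $e_{\cI\tau}$ satisfies the same Besov bound as $e_\tau$. This bounds $Y$, because for $|z-z'|\le r\le1/2$,
\[
|Y(z)-Y(z')|\lesssim e_{\cI\Xi}(z,r)+e_{\cI\Xi}(z',2r).
\]
Let $\theta(z,r)$ be the maximum of all $e_\tau^{1/n}$ and $e_{\cI\tau}^{1/n}$. Then $\kappa_r=r^{-s}\|\theta(\cdot,r)\|_{L^p}$ has $\ell^q$ norm at most $\omega(\delta)$.

\emph{A pointwise radius.} Let $\lambda_1(z)$ be the least dyadic $\Lambda\ge1$ such that $\theta(z,r)\le(r\Lambda)^\alpha$ for all dyadic $r\le1/\Lambda$. By Chebyshev's inequality,
\[
\Lambda^{sp}\,|\{\lambda_1>\Lambda\}|\le\sum_{r\le1/\Lambda}\kappa_r^p\,(r\Lambda)^{(s-\alpha)p}.
\]
Hence $\|\lambda_11_{\lambda_1>1}\|_{L^{sp,sq}}\le\omega(\delta)$. The function $\lambda_2=\max_\tau|\Pi_z\tau|_{z,2}^{1/(2-m)}$ obeys the same bound, because $p(2-m)/n>sp$. Put $\lambda_0=\lambda_11_{\lambda_1>1}+\lambda_2$.

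In the cases (B1) and (B3), let $\nu_0=\lambda_0$. In the case (B2), consider $f_r(z)=r^{2-\alpha}|\xi|_{z,r}$ for $r\le1$, and let $\kappa'_r=r^{2-s}\||\xi|_{\cdot,2r}\|_{L^p}$. Since $|\xi|_{z,r}\lesssim|\xi|_{z',2r}$ for $z'\in B_r(z)$,
\[
\|f_r\|_{L^p}\lesssim r^{s-\alpha}\kappa_r',\qquad\|f_r\|_\infty\lesssim r^{-\alpha}\kappa'_r .
\]
By interpolation, $\|f_r\|_{L^{D/\alpha,1}}\lesssim\kappa_r'$. This is summable, since $q\le1$. Thus $\nu_0=\min\{\lambda_0,(\sum_rf_r)^{1/\alpha}\}$ satisfies $\|\nu_0\|_{L^{D,\alpha}}\le\omega(\delta)$.

\emph{Regularisation.} Extend $\lambda_0,\nu_0$ to all times, by zero in the cases (B1) and (B2), and constantly in the case (B3). Let $\mathsf Mf(z)=\sup_{B\ni z}(\fint_Bf^{b'})^{1/b'}$, and set
\[
\lambda=C(1+\mathsf M\lambda_0),\qquad\nu=C(1+\mathsf M\nu_0).
\]
For large $C$, the bounds of Definition~\ref{def:controlled} hold almost everywhere. By \cite{CR80}, a power less than one of a Hardy--Littlewood maximal function is an $A_1$ weight, with a constant that does not depend on the function. This gives \eqref{eq:A1}. Since $b'<sp$, the maximal theorem and real interpolation show that $\mathsf M$ preserves the Lorentz bounds above.

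It remains to bound $\cK$. For $r\le1$ we have $\inf_{B_r(z)}f\le f^*(cr^D)$. In the case (B1) this gives $\inf_{B_r(z)}\mathsf M\lambda_0\le\omega(\delta)r^{-D/(sp)}$. In the case (B3) the same holds with $d$ in place of $D$. Both exponents are greater than $-1$, which suffices. In the case (B2),
\[
\cK(I)\lesssim|I|^{\alpha/2}+\int_0^{|I|^{1/2}}\Bigl[\bigl(r(\mathsf M\nu_0)^*(cr^D)\bigr)^\alpha+\bigl(r(\mathsf M\lambda_0)^*(cr^D)\bigr)^{2\alpha}\Bigr]\frac{dr}r .
\]
The integral is at most $\omega(\delta)$, because $sq\le s<2\alpha$. It tends to zero with $|I|$ by dominated convergence.
\end{proof}

\subsection{Well-posedness and optimality}

\begin{theorem}\label{thm:besov}
Assume one of (B1)--(B3), and let $\phi\in C_b^{\lfloor2/s\rfloor+1}$. For each model with $\|\Pi^*\|_{B^s_{p,q}}<\infty$ and each $u_0^*\in C(\T^d)$ there is a unique solution $u^*$, which exists as long as it stays bounded.

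Suppose that $u^*$ exists on $[0,T]$, and let $0<t_*<T$. For all data in a neighbourhood of $(\Pi^*,u_0^*)$, the solutions exist on $[0,T]$, belong to $B^s_{p,q}([t_*,T]\times\T^d)$, and satisfy
\begin{equation}\label{eq:besov}
\|u-\tilde u\|_{L^\infty([0,T]\times\T^d)}+\|u-\tilde u\|_{B^s_{p,q}([t_*,T]\times\T^d)}\le C\bigl(\|u_0-\tilde u_0\|_\infty+\|\Pi-\tilde\Pi\|_{B^s_{p,q}}\bigr).
\end{equation}
\end{theorem}
\begin{proof}
The first claim follows from Lemma~\ref{lem:weights} and Remark~\ref{rem:global}. Fix $M\ge\|u^*\|_\infty+\|\phi\|_{C^{k+1}}+1$. Let $\Pi,\tilde\Pi$ be within distance $\delta\le1$ of $\Pi^*$, and put
\[
\eps=\delta^{-1}\bigl(\|u_0-\tilde u_0\|_\infty+\|\Pi-\tilde\Pi\|_{B^s_{p,q}}\bigr).
\]
Apply Lemma~\ref{lem:weights} to $\Pi^*$, $\Pi-\Pi^*$, $\tilde\Pi-\Pi^*$ and $\eps^{-1}(\Pi-\tilde\Pi)$. The last three families have norm at most $\delta$. The models $\Pi,\tilde\Pi$ are $\eps$-close for a fixed multiple of the sum of the four controls. We can choose $\delta$ and $T_0$, depending only on $\Pi^*$ and $M$, so that $\cK(I)\le c$ whenever $|I|\le T_0$.

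Iterating \eqref{eq:lip} gives $\|u-\tilde u\|_\infty\lesssim\eps$ as long as both solutions are bounded by $M$. Comparison with $u^*$ shows that they are bounded by $M$ on $[0,T]$ if the neighbourhood is small enough.

Now consider two nearby points at times in $[t_*,T]$. They lie in the second half of an interval $I$ of length $\min(T_0,t_*)$, where $\mu\lesssim\lambda$. Let $w=u-\tilde u$. We use \eqref{eq:localized} when $\lambda_{zz'}|z-z'|$ is small, and the supremum bound otherwise. This gives, for all $z,z'\in\Omega$ in the slab,
\[
|w(z)-w(z')|\lesssim|(Y-\tilde Y)(z)-(Y-\tilde Y)(z')|+\eps|Y(z)-Y(z')|+\eps\min(1,\lambda_{zz'}|z-z'|)^\beta .
\]
Lemma~\ref{lem:weights} handles the first two terms. For the third,
\[
r^{-sp}\|\min(1,r\lambda)^\beta\|_{L^p}^p\lesssim\sum_{1\le\Lambda\le1/r}(r\Lambda)^{(\beta-s)p}\,\Lambda^{sp}|\{\lambda\ge\Lambda\}| .
\]
Since $\beta>s$ and $\lambda\in L^{sp,sq}$, the $p$-th root of the right-hand side lies in $\ell^q$. This proves \eqref{eq:besov}. The same argument with the first bound in \eqref{eq:localized} shows that $u\in B^s_{p,q}$.
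\end{proof}

\begin{proposition}\label{prop:sharp}
If $sp<D$, or if $sp=D$ and $q>1$, then \eqref{eq:besov} fails in every neighbourhood of the zero model. It fails already for $\phi\equiv1$ and canonical models of smooth noises.
\end{proposition}
\begin{proof}
Let $v\in C_c^\infty((0,T)\times\T^d)$, and take the canonical model of $\eta Lv$. The solution with zero initial datum is $\eta v$, and each component $\Pi\tau$ is proportional to $\eta^{n(\tau)}$. Letting $\eta\to0$ in \eqref{eq:besov} would give
\[
\|v\|_\infty\lesssim\bigl\|(N_r(v))_r\bigr\|_{\ell^q},\qquad N_r(v)=r^{2-s}\bigl\||Lv|_{\cdot,r}\bigr\|_{L^p}.
\]
Let $v_\rho$ be a bump of height $1$ on $B_\rho(z_0)$. Then $N_r(v_\rho)\lesssim\rho^{D/p-s}(r/\rho)^{2-s}$ for $r\le\rho$, and $N_r(v_\rho)\lesssim r^{D/p-s}(\rho/r)^d$ for $r\ge\rho$. If $sp<D$, letting $\rho\to0$ gives a contradiction. If $sp=D$, summing $v_\rho$ over $l$ consecutive dyadic scales gives $l\lesssim l^{1/q}$, which is false for $q>1$.
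\end{proof}

\section{Lipschitz estimates for random noise}\label{sec:random}

\subsection{Noise with few moments}

\begin{corollary}\label{cor:moments}
Assume (B1) or (B3). Let $\Pi^N$, $N\in\N\cup\{\infty\}$, be jointly measurable random models. Suppose that, for some $k_1$,
\[
\|\langle\Pi_z^N\tau,\psi^r_z\rangle\|_{L^{p/n}(\PP)}\le C\|\psi\|_{C^{k_1}}\,r^{sn+m-2}
\]
for all $N$, $z$, $\tau\in\cF$, $r\le4$ and $\psi\in C_c^\infty(B_1)$. Suppose also that each of these pairings converges in probability to its value at $N=\infty$. Fix $u_0\in C(\T^d)$ and $\phi$ as in Theorem~\ref{thm:besov}. On the event that $u^\infty$ exists on $[0,T]$, we have $u^N\to u^\infty$ uniformly on $[0,T]\times\T^d$, in probability.
\end{corollary}
\begin{proof}
Take $k_0=k_1+d+2$. Choose $s'<s$ and $p'<p$ so close to $s$ and $p$ that the symbols and the case are unchanged. Expanding test functions in Fourier series gives functions $\psi_j$, $j\in\mathbb Z^{1+d}$, with $\|\psi_j\|_{C^{k_1}}\lesssim(1+|j|)^{k_1}$ and
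\[
|f|_{z,r}\lesssim\sum_j(1+|j|)^{-k_0}|\langle f,(\psi_j)_z^{2r}\rangle|.
\]
Each pairing converges in $L^{p'/n}(\PP)$, by uniform integrability. By Minkowski's inequality, Fubini's theorem and dominated convergence, the models have finite $B^{s'}_{p',p'}$ norms and converge in this norm in probability. Apply Theorem~\ref{thm:besov}.
\end{proof}

Let $d=2$. Divide $\T^2$ into squares $Q_k$ of side $1/N$, and let $e_k=N1_{Q_k}$. Let $\zeta_k$ be i.i.d.\ with a fixed law of mean $0$ and variance $1$. Put
\[
\xi_N=\sum_k\zeta_ke_k,\qquad Y_N=K*\xi_N,\qquad c_N=\int_{\T^2}\E[Y_N\xi_N].
\]
Let $\xi$ be spatial white noise, and let $u$ be the solution of the scalar equation \eqref{eq:main} for its renormalised model \cite{Hai14}. For $\phi\in C_b^3$ this solution is global \cite{CFW26}.

\begin{theorem}\label{thm:donsker}
Let $\E|\zeta_k|^p<\infty$ for some $p>2$, let $\phi\in C_b^3$ and $u_0\in C(\T^2)$. Then the solutions of
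\[
Lu_N=\phi(u_N)\xi_N-c_N\phi'(u_N)\phi(u_N),\qquad u_N(0)=u_0,
\]
converge in law to $u$ in $C([0,1]\times\T^2)$.
\end{theorem}
\begin{proof}
We may assume $p\le4$. Choose $s\in(2/3,1)$ with $sp>2$. The trees are $\Xi$, $X_j\Xi$ and $\Xi\cI\Xi$. Define a H\"older model by $\Pi^N_z\Xi=\xi_N$ and
\[
\Pi_z^N(\Xi\cI\Xi)=(Y_N-Y_N(x))\xi_N-c_N .
\]
Since $\xi_N$ is bounded, the sums $\cR_\rho$ in Lemma~\ref{lem:rec} converge to $\phi(u)\xi_N-c_N\phi'(u)\phi(u)$ for any solution $u$. So the solution for this model is $u_N$.

By the central limit theorem and Skorokhod's representation, we may assume that $\xi_N\to\xi$ almost surely in $H^{-2}(\T^2)$. We check the hypotheses of Corollary~\ref{cor:moments} in the case (B3). Let $\bar\psi$ and $\bar K$ be the periodised time integrals of $\psi_z^r$ and $K$. Then $|\bar\psi|\lesssim r^{-2}$ and $|\nabla\bar K(y)|\lesssim|y|^{-1}$. The Marcinkiewicz--Zygmund inequality gives $\|\langle\xi_N,\bar\psi\rangle\|_{L^p}\lesssim r^{-1}$, which settles the trees with one noise.

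For the remaining tree put
\[
a(y,y')=\bar\psi(y)\bigl(\bar K(y-y')-\bar K(x-y')\bigr),\qquad a_{kl}=\langle a,e_k\otimes e_l\rangle,\qquad\bar K_k(w)=\fint_{Q_k}\bar K(w-y')\,dy'.
\]
The pairing equals
\[
\sum_{k\ne l}a_{kl}\zeta_k\zeta_l+\sum_ka_{kk}(\zeta_k^2-1)+\sum_k\int_{Q_k}\bar\psi(y)\bigl(\bar K_k(y)-c_N-\bar K_k(x)\bigr)dy .
\]

The first sum has $L^2(\PP)$ norm at most $\sqrt2\|a\|_{L^2}\lesssim\log(8/r)$. If $a$ is replaced by a smooth product $f\otimes g$, the law of large numbers shows that it converges in probability to $\xi(f)\xi(g)-\langle f,g\rangle$. By density, the first sum converges to the double Wiener integral $I_2(a)$.

For $y\in Q_k$ we have $|\nabla\bar K_k(w)|\lesssim(|w-y|+1/N)^{-1}$. Hence $|a_{kk}|\lesssim(1+rN)^{-2}\log(2+rN)$, and at most $C(1+rN)^2$ of these numbers are nonzero. By the von Bahr--Esseen inequality, the second sum has $L^{p/2}(\PP)$ norm at most
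\[
C\Bigl(\sum_k|a_{kk}|^{p/2}\Bigr)^{2/p}\lesssim(1+rN)^{4/p-2}\log(2+rN).
\]
This is bounded, and it tends to $0$ as $N\to\infty$.

In the third sum, the function $\sum_k1_{Q_k}(y)\bar K_k(y)-c_N$ is uniformly bounded, is $1/N$-periodic and has mean zero. So it tends weakly to $0$. The function $\sum_k1_{Q_k}\bar K_k(x)$ converges to $\bar K(x-\cdot)$, and is uniformly bounded, in every $L^a$ with $a<\infty$. The third sum is therefore $O(r^{2s-2})$, and it converges.

The limit $I_2(a)-\langle\bar K(x-\cdot),\bar\psi\rangle$ is the renormalised model of $\xi$. It satisfies the same bounds by Fatou's lemma.
\end{proof}

\subsection{Integrable Lipschitz constants}
Let $\xi$ be a centred Gaussian variable in a separable Banach space of distributions on $\R\times\T^d$, with Cameron--Martin space $\cH$. Let $\xi_\epsilon$ be its convolution with a mollifier supported in $B_\epsilon(0)$. For each $\epsilon\in(0,1]$ let $\zeta\mapsto\Pi^\epsilon(\zeta)$ map smooth noises to H\"older models. We assume the following.
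\begin{itemize}
\item[(G1)] For $\tau\in\cF$, the map $\zeta\mapsto\Pi^\epsilon(\zeta)\tau$ is a polynomial of degree at most $n(\tau)$, continuous for $\|\cdot\|_\alpha$.
\item[(G2)] The solutions on an interval $I$ for the model $\Pi^\epsilon(\zeta)$ depend on $\zeta$ only through $\zeta|_{I\times\T^d}$.
\item[(G3)] The models $\Pi^\epsilon(\xi_\epsilon)$ are bounded in $L^2(\PP;\|\cdot\|_\alpha)$ and converge there to a model $\Pi$.
\item[(G4)] There is $\kappa\in[0,\alpha)$, the \emph{memory exponent}, with the following property. If $I$ runs over the dyadic subintervals of $[0,1]$ of length $2^{-j}$, and $f_I$ are test functions supported in $3I\times\T^d$, then
\[
\E\,\xi\Bigl(\sum_If_I\Bigr)^2\le C2^{j\kappa}\sum_I\E\,\xi(f_I)^2 .
\]
\end{itemize}

Renormalised canonical models satisfy (G1) by construction. They satisfy (G2) because, by \cite{BCCH21}, their solutions solve a classical equation $Lu=\phi(u)\zeta+C_\epsilon(u,\nabla u)$ whose counterterm does not depend on $\zeta$. Condition (G3) is the conclusion of the BPHZ theorem \cite{HS24}.

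Condition (G4) holds with $\kappa=0$ for noise that is fractional in time with Hurst index $H\le1/2$. Indeed, the variance is then the square of a Hilbert-space-valued $\dot H^{1/2-H}(\R)$ norm, and at most six $f_I$ contribute to its Gagliardo integrand at any pair of times. For example, all four conditions hold for $d=1$ and noise that is white in space, with $3/8<H\le1/2$ and $\alpha$ slightly below $2H-1/2$.

Let $\phi$ be smooth and supported in $\{|u|\le M\}$. By Remark~\ref{rem:global}, the solution maps $\Phi_{t,t'}$ from time $t$ to time $t'$ preserve the ball of radius $M$ in $C(\T^d)$. Let $\cL(\Pi)$ be the supremum of their Lipschitz constants on this ball, over $0\le t\le t'\le1$.

\begin{theorem}\label{thm:cll}
Under (G1)--(G4),
\[
\PP(\log\cL(\Pi)>N)\le C\exp(-cN^{1+\alpha-\kappa}),\qquad N>0.
\]
In particular, $\cL(\Pi)$ has moments of all orders. For any other H\"older model $\tilde\Pi$ and a common initial datum in the ball,
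\begin{equation}\label{eq:rate}
\|u-\tilde u\|_\infty\le C\cL(\Pi)\bigl(\langle\Pi\rangle+\langle\tilde\Pi\rangle\bigr)^{2/\alpha}\|\Pi-\tilde\Pi\|_\alpha .
\end{equation}
\end{theorem}

Thus a rate of convergence of models in every $L^p(\PP)$ gives the same rate for the solutions. We first recall a classical fact on Gaussian polynomials, which goes back to Borell, and include a proof.

\begin{lemma}\label{lem:shift}
Let $Q$ be a continuous polynomial of degree at most $n$ with values in a normed space. Then
\[
\E\sup_{h\in\cH}(1+\|h\|)^{-2n}\|Q(\xi+h)\|^2\le C_n\E\|Q(\xi)\|^2 .
\]
\end{lemma}
\begin{proof}
By restricting $Q$ to lines, it suffices to take the supremum over $\|h\|\le1$. Let $\xi'$ be an independent copy of $\xi$, and put $Q_\theta(x)=\E'Q(\theta x+\sqrt{1-\theta^2}\,\xi')$. This is a polynomial in $\theta$ of degree at most $n$, and $Q_1=Q$. So $Q$ is a fixed linear combination of $n+1$ of the $Q_\theta$ with $\theta\in[0,1/2]$. For these, the Cameron--Martin formula and the Cauchy--Schwarz inequality give
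\[
\|Q_\theta(x+h)\|^2\le e\,\E'\|Q(\theta x+\sqrt{1-\theta^2}\,\xi')\|^2 .
\]
Now integrate in $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cll}]
As in \cite{CLL13}, we count intervals using Borell's inequality. On each interval we replace the Cameron--Martin shift by the smallest shift that agrees with it nearby.

By (G1), (G3) and Lemma~\ref{lem:shift}, there are $C_1$ and sets $E_\epsilon$ of Gaussian measure at least $1/2$ such that
\[
\bigl\langle\Pi^\epsilon((x+h)_\epsilon)\bigr\rangle\le C_1(1+\|h\|),\qquad x\in E_\epsilon,\ h\in\cH .
\]
Let $\Lambda\ge1$. By Borell's inequality \cite{Bor75}, with probability at least $1-e^{-\Lambda^2/2}$ we can write $\xi=x+h$ with $x\in E_\epsilon$ and $\|h\|\le\Lambda$. We work on this event.

Identify $\cH$ with the closed span of the variables $\xi(f)$. For a dyadic interval $I$, let $h_I$ be the projection of $h$ onto the closed span of those $\xi(f)$ with $f$ supported in $3I\times\T^d$. Then $h_I=h$ in the interior of $3I\times\T^d$. At the level $|I|=2^{-j}$, (G4) gives
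\[
\sum_I\|h_I\|^2=\Bigl\langle h,\sum_Ih_I\Bigr\rangle\le\Lambda\Bigl(C2^{j\kappa}\sum_I\|h_I\|^2\Bigr)^{1/2},
\]
so that $\sum_I\|h_I\|^2\le C2^{j\kappa}\Lambda^2$.

Call $I$ \emph{good} if $C_1|I|^{\alpha/2}(1+\|h_I\|)\le c_1$. Here $c_1$ is so small that, by Example~\ref{ex:holder}, Theorem~\ref{thm:local} applies to $\Pi^\epsilon((x+h_I)_\epsilon)$ on all subintervals of $I$. Apart from finitely many levels, a bad interval has $\|h_I\|^2\gtrsim2^{j\alpha}$. The total number of bad intervals is therefore at most
\[
C\sum_{j\ge0}\min\bigl(2^j,\,2^{-j(\alpha-\kappa)}\Lambda^2\bigr)\lesssim\Lambda^{2/(1+\alpha-\kappa)} .
\]
Starting from $[0,1]$, bisect bad intervals until none is left. We obtain a partition into $O(\Lambda^{2/(1+\alpha-\kappa)})$ good intervals, each of length at least $c\Lambda^{-2/\alpha}$.

If $\epsilon$ is small in terms of $\Lambda$, then $(x+h_I)_\epsilon=\xi_\epsilon$ on $I\times\T^d$ for each of these intervals. By (G2) and \eqref{eq:lip}, the flow of $\Pi^\epsilon(\xi_\epsilon)$ is $C$-Lipschitz within each of them. Consequently
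\[
\PP\bigl(\log\cL(\Pi^\epsilon(\xi_\epsilon))>C\Lambda^{2/(1+\alpha-\kappa)}\bigr)\le e^{-\Lambda^2/2}.
\]
Along a subsequence the models converge almost surely. By Theorem~\ref{thm:local} the flows then converge pointwise, so $\cL(\Pi)\le\liminf\cL(\Pi^\epsilon(\xi_\epsilon))$. Fatou's lemma gives the tail bound.

For \eqref{eq:rate}, divide $[0,t]$ into $O((\langle\Pi\rangle+\langle\tilde\Pi\rangle)^{2/\alpha})$ equal intervals $[t_i,t_{i+1}]$ on which Theorem~\ref{thm:local} applies with $\eps=\|\Pi-\tilde\Pi\|_\alpha$. Each term of
\[
u(t)-\tilde u(t)=\sum_i\bigl(\Phi_{t_{i+1},t}\Phi_{t_i,t_{i+1}}\tilde u(t_i)-\Phi_{t_{i+1},t}\tilde u(t_{i+1})\bigr)
\]
then has norm at most $C\cL(\Pi)\eps$.
\end{proof}

\begin{thebibliography}{BCCH21}
\bibitem[BCCH21]{BCCH21} Y. Bruned, A. Chandra, I. Chevyrev, M. Hairer. Renormalising SPDEs in regularity structures. \emph{J. Eur. Math. Soc.} 23 (2021).
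\bibitem[BH23]{BH23} I. Bailleul, M. Hoshino. Random models on regularity-integrability structures. Preprint, 2023.
\bibitem[Bor75]{Bor75} C. Borell. The Brunn--Minkowski inequality in Gauss space. \emph{Invent. Math.} 30 (1975).
\bibitem[CFW26]{CFW26} A. Chandra, G. de Lima Feltes, H. Weber. A priori bounds for the generalised parabolic Anderson model. \emph{Comm. Pure Appl. Math.} 79 (2026).
\bibitem[CGP17]{CGP17} K. Chouk, J. Gairing, N. Perkowski. An invariance principle for the two-dimensional parabolic Anderson model with small potential. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 5 (2017).
\bibitem[CLL13]{CLL13} T. Cass, C. Litterer, T. Lyons. Integrability and tail estimates for Gaussian rough differential equations. \emph{Ann. Probab.} 41 (2013).
\bibitem[CR80]{CR80} R. Coifman, R. Rochberg. Another characterization of BMO. \emph{Proc. Amer. Math. Soc.} 79 (1980).
\bibitem[CZ61]{CZ61} A. P. Calder\'on, A. Zygmund. Local properties of solutions of elliptic partial differential equations. \emph{Studia Math.} 20 (1961).
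\bibitem[CZ20]{CZ20} F. Caravenna, L. Zambotti. Hairer's reconstruction theorem without regularity structures. \emph{EMS Surv. Math. Sci.} 7 (2020).
\bibitem[DZ16]{DZ16} P. Dey, N. Zygouras. High temperature limits for $(1+1)$-dimensional directed polymer with heavy-tailed disorder. \emph{Ann. Probab.} 44 (2016).
\bibitem[ES26]{ES26} S. Esquivel, F. Schwarzfischer. A priori bounds for the generalized parabolic Anderson model in the full subcritical regime. arXiv:2608.22911.
\bibitem[FKZ24]{FKZ24} P. Friz, H. Kern, P. Zorin-Kranich. Lipschitz estimates in the Besov settings for Young and rough differential equations. Preprint, 2024.
\bibitem[FS22]{FS22} P. Friz, B. Seeger. Besov rough path analysis. \emph{J. Differential Equations} 339 (2022).
\bibitem[GR25]{GR25} M. Ghani Varzaneh, S. Riedel. An integrable bound for rough stochastic partial differential equations with applications to invariant manifolds and stability. \emph{J. Funct. Anal.} 288 (2025).
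\bibitem[Hai14]{Hai14} M. Hairer. A theory of regularity structures. \emph{Invent. Math.} 198 (2014).
\bibitem[Haj96]{Haj96} P. Haj{\l}asz. Sobolev spaces on an arbitrary metric space. \emph{Potential Anal.} 5 (1996).
\bibitem[HL17]{HL17} M. Hairer, C. Labb\'e. The reconstruction theorem in Besov spaces. \emph{J. Funct. Anal.} 273 (2017).
\bibitem[Hos23]{Hos23} M. Hoshino. A semigroup approach to the reconstruction theorem and the multilevel Schauder estimate. Preprint, 2023.
\bibitem[HS24]{HS24} M. Hairer, R. Steele. The BPHZ theorem for regularity structures via the spectral gap inequality. \emph{Arch. Ration. Mech. Anal.} 248 (2024).
\bibitem[KT22]{KT22} F. Kunick, P. Tsatsoulis. Gradient-type estimates for the dynamic $\varphi^4_2$-model. Preprint, 2022.
\bibitem[SS26]{SS26} J. Sauer, R. Steele. Pathwise global-in-time existence for the generalised KPZ equation in the full subcritical regime. arXiv:2609.09096.
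\bibitem[ZK23]{ZK23} P. Zorin-Kranich. The reconstruction theorem in quasinormed spaces. \emph{Rev. Mat. Iberoam.} 39 (2023).
\end{thebibliography}

\end{document}
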